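\documentclass[12pt]{amsart}
\usepackage{latexsym,enumerate}
\usepackage{amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Irr}{\mathrm{Irr}}
\newcommand{\IBr}{\mathrm{IBr}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\bl}{\mathrm{bl}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bO}{\mathbf{O}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\Av}{\mathsf{M}}

\begin{document}

\title[Gauss sums and $p$-Brauer characters]
{Gauss sums and the number of $p$-Brauer characters in a block}
\author{Claude}
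\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $B$ be a $p$-block of a finite $p$-solvable group $G$ with defect
group $D$, and let $\chi\in\Irr(B)$ have height zero. We prove that
the number $l(B)$ of irreducible Brauer characters in $B$ is at most
$|D|$ times the contribution of the $p$-regular elements to the norm
of $\chi$. For the principal block $B_0$ this says that $G$ has at
least $l(B_0)|G|_{p'}$ elements of order prime to $p$. The inequality
comes from a structure theorem: products of Gauss sums diagonalize the
Cartan matrix of $B$ over the cyclotomic integers, and the diagonal
entries are the orders of the vertices of the simple modules.

The classification of finite simple groups is not used. Summing the
inequality over the subsections gives Brauer's $k(B)$-conjecture for
$p$-solvable groups, and so the $k(GV)$-theorem, whose published proof
depends on the classification. We also extend the $k(GV)$-theorem to
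linear groups of order divisible by $p$, with blocks in place of
characters.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finite group, $p$ a prime and $B$ a $p$-block of $G$ with
defect group $D$. A basic task of block theory is to estimate the
numbers $k(B)=|\Irr(B)|$ and $l(B)=|\IBr(B)|$. For the principal block
$B_0$, Hung, Sambale and Tiep \cite{HST} studied lower bounds for
$l(B_0)$ in terms of the number of classes of $p$-elements. Here we
look for an upper bound in terms of the $p$-regular elements.

Write $G^0$ for the set of $p$-regular elements of $G$, and put
\[
[\alpha,\beta]^0:=\frac{1}{|G|}\sum_{x\in G^0}\alpha(x)\overline{\beta(x)}.
\]
The inequality in question is
\begin{equation}\label{eq:main}
l(B)\le |D|\,[\eta,\eta]^0,
\end{equation}
where $\eta$ is a generalized character in $B$ of height zero, that
is, $\eta(1)_p=|G:D|_p$. Both $k(B)$ and the norm of a character are
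sums over the $B$-subsections. In this sense \eqref{eq:main} is a
term-by-term form of Brauer's conjecture that $k(B)\le|D|$.
Inequalities of this kind go back to Brauer \cite{Bra}. To our
knowledge, the question whether \eqref{eq:main} always holds was first
raised by Murai \cite{Mur}. We answer it for $p$-solvable groups, in a
stronger form.

\begin{theorem}\label{thm:ineq}
Let $B$ be a $p$-block of a finite $p$-solvable group $G$, and let
$\eta$ be a generalized character of height zero in $B$. Then
\[
\sum_{\varphi\in\IBr(B)}\frac{\varphi(1)_p}{|G|_p}\le[\eta,\eta]^0.
\]
In particular, \eqref{eq:main} holds, and
\[
l(B_0)\le\sum_{\varphi\in\IBr(B_0)}\varphi(1)_p\le\frac{|G^0|}{|G|_{p'}}.
\]
\end{theorem}

The last quotient is an integer by a theorem of Frobenius. It equals
$l(B_0)=p-1$ for the Frobenius group $C_p\rtimes C_{p-1}$, which is
also extremal for the lower bound in \cite{HST}.

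The essential case is $G=V\rtimes H$, where the $p'$-group $H$ acts
faithfully on an elementary abelian $p$-group $V$. Then
\eqref{eq:main} reads
\begin{equation}\label{eq:knorr}
k(H)\le\frac1{|H|}\sum_{h\in H}|V:\bC_V(h)|\,|\eta(h)|^2
\qquad\text{whenever }p\nmid\eta(1).
\end{equation}
Kn\"orr \cite{Kno} introduced the generalized character
$\delta(h)=|V:\bC_V(h)|$ and proved \eqref{eq:knorr} for abelian $H$.
He also showed that $k(V\rtimes H)\le|V|$ as soon as \eqref{eq:knorr}
holds for the stabilizer of one vector. Gow \cite{Gow} and Robinson
and Thompson \cite{RT} treated self-dual modules, and the idea of
taking a square root of $\delta$ comes from their work. The
$k(GV)$-problem was then solved by searching, with the classification
of finite simple groups, for vectors with suitable stabilizers; see
\cite{GMRS,Sch}. This route does not give \eqref{eq:knorr} for $H$
itself.

Our main observation is that $\delta=\theta\overline\theta$ for
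\emph{every} module, where $\theta$ is a generalized character with
cyclotomic integer coefficients whose values are products of Gauss
sums. This leads to a description of the Cartan form.

Let $R$ be the ring of all cyclotomic integers, and let $\fp$ be a
maximal ideal of $R$ containing $p$. Let $R\IBr(B)$ be the $R$-span of
$\IBr(B)$. An element $\eta\in R\IBr(B)$ has \emph{height zero} if
$\eta(1)/|G:D|_p\notin\fp$. A \emph{Gauss basis} of $B$ is a basis
$(\Psi_i)$ of the complex span of $\IBr(B)$ which is orthogonal for
$[\ ,\ ]^0$ and has the following two properties, for all $i$ and all
$\eta\in R\IBr(B)$:
\begin{enumerate}[\rm(a)]
\item $[\eta,\Psi_i]^0\in R$;
\item $[\eta,\Psi_i]^0\notin\fp$ if and only if $\eta$ has height zero.
\end{enumerate}
By (a), each $\Psi_i$ is an $R$-linear combination of the projective
indecomposable characters. So a Gauss basis diagonalizes the Cartan
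matrix, viewed as a Hermitian form over $R$.

\begin{theorem}\label{thm:basis}
Every $p$-block $B$ of a finite $p$-solvable group $G$ has a Gauss
basis $(\Psi_\varphi)_{\varphi\in\IBr(B)}$ with
$[\Psi_\varphi,\Psi_\varphi]^0=|G|_p/\varphi(1)_p$.
\end{theorem}

Recall that $|G|_p/\varphi(1)_p$ is the order of a vertex of $\varphi$
when $G$ is $p$-solvable. Applying Theorem~\ref{thm:basis} to the
centralizers of $p$-elements, we obtain a weighted form of Brauer's
inequality.

\begin{corollary}\label{cor:kB}
Let $B$ be a $p$-block of a finite $p$-solvable group $G$ with defect
group $D$. Then
\[
\sum_{(u,b)}\ \sum_{\varphi\in\IBr(b)}\frac{\varphi(1)_p}{|\bC_G(u)|_p}\le1,
\]
where $(u,b)$ runs over representatives of the conjugacy classes of
$B$-subsections. The sum has $k(B)$ terms, each at least $1/|D|$. In
particular, $k(B)\le|D|$.
\end{corollary}

The last assertion is known by \cite{Nag,GMRS}, but the present proof
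is free of the classification.

The function $\theta$ exists for all finite groups. When $p$ divides
$|H|$, the inequality $k(V\rtimes H)\le|V|$ may fail; see \cite{GM}
for this non-coprime problem. It becomes true without exception if one
counts blocks instead of characters. Let $\bl(H)$ denote the number of
$p$-blocks of $H$.

\begin{theorem}\label{thm:linear}
Let $H$ be any finite group and $V$ a finite faithful
$\FF_pH$-module. Then
\[
\bl(H)\le\frac1{|H|}\sum_{h\in H}|V:\bC_V(h_{p'})|
\qquad\text{and}\qquad
\sum_{v}\bl(\bC_H(v))\le|V|,
\]
where $v$ runs over representatives of the $H$-orbits on $V$.
\end{theorem}

For $p\nmid|H|$ the second inequality is the $k(GV)$-theorem.

For the principal block, the bound of Theorem~\ref{thm:ineq} extends
to many groups that are not $p$-solvable.

\begin{theorem}\label{thm:principal}
Let $G$ be a finite group whose $p$-fusion system is that of a
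$p$-solvable group; for instance, let $G$ have abelian Sylow
$p$-subgroups. Then the number of conjugacy classes of $B_0$-weights
is at most $|G^0|/|G|_{p'}$. Hence the blockwise Alperin weight
conjecture implies that $|G^0|\ge l(B_0)|G|_{p'}$.
\end{theorem}

A proof of that conjecture is given in the recent preprint
\cite{OAI}. No other statement in this paper depends on it.

We do not prove \eqref{eq:main} for arbitrary blocks. We propose that
every block has a Gauss basis, the norms being the orders of the
$p$-subgroups in its weights. The step through a normal $p$-subgroup
is proved below for all finite groups.

The paper is organized as follows. In Section~\ref{sec:gauss} we
construct $\theta$. In Section~\ref{sec:normal} we show that
multiplication by $\theta$ carries the Cartan form of a group to that
of its quotient by an elementary abelian normal $p$-subgroup.
Section~\ref{sec:solvable} contains the proofs of
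Theorems~\ref{thm:ineq} and~\ref{thm:basis} and of
Corollary~\ref{cor:kB}, and Section~\ref{sec:alperin} deals with
weights and Theorem~\ref{thm:principal}. In Section~\ref{sec:further}
we prove Theorem~\ref{thm:linear} and discuss examples. That proof
needs only Section~\ref{sec:gauss} and the function \eqref{eq:eps}.


\section{Gauss sums}\label{sec:gauss}

We follow \cite{Nav} for standard facts on blocks. The field
$\FF:=R/\fp$ is an algebraic closure of $\FF_p$, and Brauer characters
are taken with respect to $\fp$. We write $R\Irr(G)$ for the ring of
$R$-linear combinations of $\Irr(G)$, and $\alpha^0$ for the
restriction of a class function $\alpha$ to $G^0$.

Let $\Av(a)$ denote the average of the Galois conjugates of a
cyclotomic number $a$. The map $\Av$ is $\mathbb{Q}$-linear. The
conjugates of $|a|^2$ are the numbers $|a^\sigma|^2$, so the inequality
of arithmetic and geometric means gives
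\begin{equation}\label{eq:amgm}
\Av(|a|^2)\ge1\qquad\text{for }0\neq a\in R.
\end{equation}
We also need the following well-known fact.

\begin{lemma}\label{lem:brauer}
Let $f$ be an $R$-valued class function on $G$ with $f(g)=f(g_{p'})$
for all $g\in G$. Then $|G|_{p'}f\in R\Irr(G)$.
\end{lemma}

\begin{proof}
Let $P\times K$ be a nilpotent subgroup of $G$, with $P$ a $p$-group
and $K$ a $p'$-group. On this subgroup, $|G|_{p'}f$ is inflated from
$K$ and takes values in $|K|R$. So it lies in $R\Irr(P\times K)$. Now
apply Brauer's characterization of characters.
\end{proof}

\begin{theorem}\label{thm:theta}
Let $H$ be a finite group and $V$ a finite $\FF_pH$-module. There is
$\theta=\theta_V\in R\Irr(H)$ such that, for all $h\in H$:
\begin{enumerate}[\rm(i)]
\item $|\theta(h)|^2=|V:\bC_V(h_{p'})|$;
\item $\theta(h)=1$ if $h_{p'}$ acts trivially on $V$, and
$\theta(h)\in\fp$ otherwise.
\end{enumerate}
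\end{theorem}

The values of $\theta$ will be Gauss sums of the kind studied by Kondo
\cite{Kon}, that is, tame local constants. The Euler product below is
modelled on Weil's proof of the Hasse--Davenport relation. The idea of
forming it over a ring of coefficients is taken from Deligne's theory
of local constants \cite{Del}.

\begin{proof}
\emph{Step 1: definition of $\theta$.} Choose generators $\gamma_d$ of
the groups $\FF_{p^d}^\times$ such that
\[
\gamma_d=\gamma_{de}^{(p^{de}-1)/(p^d-1)}\qquad\text{for all }d,e\ge1.
\]
This is possible because a generator of a quotient of a finite cyclic
group lifts to a generator. Let $\psi_d$ be the additive character of
$\FF_{p^d}$ obtained by composing the trace to $\FF_p$ with
$a\mapsto\exp(2\pi\sqrt{-1}\,a/p)$. For $\zeta\in\CC$ with
$\zeta^{p^d-1}=1$, put
\[
\Gamma_d(\zeta):=-\sum_{i=0}^{p^d-2}\zeta^i\psi_d(\gamma_d^i)\in R.
\]
Up to sign, this is the Gauss sum of the character
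$\gamma_d\mapsto\zeta$. The following facts are classical; see
\cite[Chapters 8, 10 and 11]{IR}.
\begin{itemize}
\item $\Gamma_d(1)=1$, and $|\Gamma_d(\zeta)|^2=p^d$ if $\zeta\ne1$.
\item $\Gamma_d(\zeta^p)=\Gamma_d(\zeta)$.
\item $\Gamma_{de}(\zeta)=\Gamma_d(\zeta)^e$. This is the
Hasse--Davenport relation, as $\gamma_d$ is the norm of $\gamma_{de}$.
\end{itemize}
All values of $\psi_d$ are $1$ modulo $\fp$. Hence, if $\zeta\neq1$,
then $\Gamma_d(\zeta)\equiv-\sum_i\zeta^i=0\pmod\fp$.

Let $n=\dim V$. For $h\in H$, let $\zeta_1,\dots,\zeta_n$ be the
complex $p'$-roots of unity that lift the eigenvalues of $h$ on $V$.
This multiset depends only on $h_{p'}$. It is stable under
$\zeta\mapsto\zeta^p$, because $V$ is defined over $\FF_p$. For an
orbit $O$ of this map, let $m_O$ be the common multiplicity of its
members, and put $\Gamma(O):=\Gamma_{|O|}(\zeta)$ for any $\zeta\in O$.
We define
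\[
\theta(h):=\prod_O\Gamma(O)^{m_O}.
\]
Then $\theta$ is an $R$-valued class function with
$\theta(h)=\theta(h_{p'})$. The eigenvalue $1$ has multiplicity
$\dim\bC_V(h_{p'})$, so (i) and (ii) hold.

Put $A:=R\Irr(H)$. By Lemma~\ref{lem:brauer}, $|H|_{p'}\theta\in A$.
It remains to show that $p^c\theta\in A$ for some $c\ge0$.

\smallskip
\emph{Step 2: two operators over $A$.} Let
$f_h(X):=\prod_{j}(X-\zeta_j)$. Up to sign, its coefficients are the
values at $h_{p'}$ of the Brauer characters of the exterior powers of
$V$. As functions of $h$ they are generalized characters, by
\cite[Lemma 2.15]{Nav}. So there is a monic $f\in A[X]$ of degree $n$
whose value at each $h$ is $f_h$. We have
\[
f_h(X^p)=\prod_j(X^p-\zeta_j)=\prod_j(X^p-\zeta_j^p),
\]
and this is divisible by $f_h(X)$. Thus the remainder of $f(X^p)$
modulo $f(X)$ vanishes at every $h$, and so it is zero.

Consequently, the free $A$-module $M:=A[X]/(f)$ of rank $n$ carries
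the $A$-linear operators
\[
\tau\colon F(X)\mapsto XF(X),\qquad\phi\colon F(X)\mapsto F(X^p).
\]
They satisfy $\phi\tau=\tau^p\phi$.

Now evaluate at a fixed $h$. Then $M$ becomes the direct sum of the
algebras $M_\zeta=\CC[X]/(X-\zeta)^{m_\zeta}$, where $\zeta$ runs over
the distinct roots of $f_h$ and $m_\zeta$ is the multiplicity. The
operator $\tau$ preserves each $M_\zeta$, and $\phi$ maps
$M_{\zeta^p}$ to $M_\zeta$. If $\zeta^{p^d}=\zeta$, then
\[
X^{p^d}-\zeta\equiv p^d(X-\zeta)\pmod{(X-\zeta)^2}.
\]
So, in the basis $(X-\zeta)^j$ with $0\le j<m_\zeta$, both $\tau$ and
$\phi^d$ act triangularly on $M_\zeta$, with diagonal entries $\zeta$
and $p^{dj}$ respectively. Therefore
\begin{equation}\label{eq:trace}
\tr(\tau^i\phi^d)=\sum_{\zeta^{p^d}=\zeta}\zeta^i\sum_{j<m_\zeta}p^{dj}
\qquad(i\ge0,\ d\ge1).
\end{equation}
This trace depends only on $i$ modulo $p^d-1$, and it does not change
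when $i$ is replaced by $pi$. Taking $i=0$, we find
\begin{equation}\label{eq:det}
\det(1-T\phi)=\prod_O\prod_{j<m_O}\bigl(1-(p^jT)^{|O|}\bigr).
\end{equation}

\smallskip
\emph{Step 3: an Euler product.} From each orbit of $y\mapsto y^p$ on
$\FF^\times$ choose an element $y=\gamma_d^i$, where $d$ is the length
of the orbit. Form the product over these elements
\[
L(T):=\prod_y\det\bigl(1-\psi_d(y)\,T^d\,\tau^i\phi^d\bigr)^{-1}\in A[[T]].
\]
For $e\ge1$, put $i':=i(p^{de}-1)/(p^d-1)$. Then
\[
(\tau^i\phi^d)^e=\tau^{i'}\phi^{de},\qquad y=\gamma_{de}^{i'},\qquad
\psi_d(y)^e=\psi_{de}(y).
\]
Evaluate at $h$ and take logarithms. Using \eqref{eq:trace} and then
the Hasse--Davenport relation, we obtain
\begin{align*}
\log L(T)&=\sum_{d\ge1}\frac{T^d}{d}\sum_{i=0}^{p^d-2}
\psi_d(\gamma_d^i)\,\tr(\tau^i\phi^d)\\
&=-\sum_{d\ge1}\frac{T^d}{d}\sum_{\zeta^{p^d}=\zeta}\Gamma_d(\zeta)
\sum_{j<m_\zeta}p^{dj}\\
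&=-\sum_O\sum_{j<m_O}\sum_{e\ge1}\frac1e
\bigl(\Gamma(O)(p^jT)^{|O|}\bigr)^e.
\end{align*}
Hence the value of $L(T)$ at $h$ is the polynomial
\[
\prod_O\prod_{j<m_O}\bigl(1-\Gamma(O)(p^jT)^{|O|}\bigr),
\]
which has degree $n$.

Let $\Delta\in A$ be the coefficient of $T^n$ in $\det(1-T\phi)$.
Comparison with \eqref{eq:det} shows that the coefficient of $T^n$ in
$L(T)$ is $\Delta\theta$. Thus $\Delta\theta\in A$. By \eqref{eq:det},
every value of $\Delta$ is a power of $p$ up to sign. Expanding the
identity $\prod_a(\Delta-a)=0$, where $a$ runs over these values, we
see that $p^c\in\Delta A$ for some $c$. Therefore $p^c\theta\in A$, as
required.
\end{proof}


\section{Normal \texorpdfstring{$p$}{p}-subgroups}\label{sec:normal}

In this section $G$ is an arbitrary finite group. Recall that
$R\IBr(B)$ is spanned by the $\chi^0$ with $\chi\in\Irr(B)$, and that
these modules are orthogonal for distinct blocks.

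Let $\lambda_B\colon\bZ(\FF G)\to\FF$ be the central character of $B$.
For an $R$-valued class function $f$ on $G^0$, let $z_f\in\bZ(\FF G)$
be the reduction modulo $\fp$ of $\sum_{x\in G^0}f(x^{-1})x$, and put
$\varepsilon_B(f):=\lambda_B(z_f)$. For every $\chi\in\Irr(B)$ we have
\begin{equation}\label{eq:eps}
\varepsilon_B(f)=\frac{|G|}{\chi(1)}[f,\chi]^0+\fp .
\end{equation}
In particular, $\varepsilon_B$ vanishes on $R\IBr(B')$ for every block
$B'\neq B$. Note also that $\varepsilon_B(f)$ depends only on the
values of $f$ modulo $\fp$. The next lemma is essentially due to
Brauer.

\begin{lemma}\label{lem:height}
An element $\eta\in R\IBr(B)$ has height zero if and only if
$\varepsilon_B(\eta)\neq0$.
\end{lemma}

\begin{proof}
Fix $\chi\in\Irr(B)$ of height zero. For $\psi\in\Irr(B)$ we have
$[\psi,\chi]^0=[\chi,\psi]^0$. Applying \eqref{eq:eps} once with
$\chi$ and once with $\psi$ gives
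$\varepsilon_B(\psi^0)=(\psi(1)/\chi(1))\,\varepsilon_B(\chi^0)$. By
linearity,
\[
\varepsilon_B(\eta)=\frac{\eta(1)}{\chi(1)}\,\varepsilon_B(\chi^0)
\qquad\text{for all }\eta\in R\IBr(B).
\]
It remains to see that $\varepsilon_B(\chi^0)\ne0$. Otherwise
$\varepsilon_B$ vanishes on all $R$-linear combinations of $\IBr(G)$.
By Lemma~\ref{lem:brauer}, the function $f$ on $G^0$ with
$f(1)=|G|_{p'}$ and all other values zero is such a combination. But
$\varepsilon_B(f)=|G|_{p'}+\fp\neq0$.
\end{proof}

Now let $V$ be an elementary abelian normal $p$-subgroup of $G$, and
put $\overline G:=G/V$. For $x\in G^0$, the $p$-regular elements of
the coset $xV$ are the $|V:\bC_V(x)|$ conjugates of $x$ under $V$. We
identify the class functions on $G^0$ with those on $\overline G^0$.
Then $\IBr(B)$ is the disjoint union of the sets $\IBr(\overline b)$,
where $\overline b$ runs over the blocks of $\overline G$ contained
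in $B$.

Apply Theorem~\ref{thm:theta} to the action of $G/\bC_G(V)$ on $V$,
and regard $\theta=\theta_V$ as a class function on $G^0$.

\begin{proposition}\label{prop:descent}
With this notation, the following hold.
\begin{enumerate}[\rm(i)]
\item $[\theta\alpha,\theta\beta]^0_{\overline G}=|V|\,[\alpha,\beta]^0_G$
for all class functions $\alpha,\beta$ on $G^0$.
\item Multiplication by $\theta$ maps $R\IBr(B)$ into itself.
\item $\varepsilon_{\overline b}(\theta\eta)=\varepsilon_B(\eta)$ for
all $\eta\in R\IBr(B)$ and all blocks $\overline b$ of $\overline G$
contained in $B$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Count the $p$-regular elements of $G$ coset by coset. By
Theorem~\ref{thm:theta}(i), the coset of $x\in G^0$ contains
$|\theta(x)|^2$ of them.

(ii) The block idempotent of $B$ lies in $\FF\bC_G(V)$, since $V$ is a
normal $p$-subgroup. So the tensor product of a module in $B$ with a
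module for $G/\bC_G(V)$ lies in $B$ again. By
Theorem~\ref{thm:theta}, $\theta$ is an $R$-linear combination of
Brauer characters of $G/\bC_G(V)$.

(iii) By Theorem~\ref{thm:theta}(ii), we have
$\theta(x)\equiv|V:\bC_V(x)|\pmod\fp$ for $x\in G^0$. Hence the
natural map $\FF G\to\FF\overline G$ sends $z_\eta$ to the element
$z_{\theta\eta}$ formed in $\overline G$. Finally, $\lambda_B$ is the
composition of this map with $\lambda_{\overline b}$.
\end{proof}

\begin{corollary}\label{cor:lift}
Suppose that every block of $\overline G$ contained in $B$ has a Gauss
basis, and let $(\overline\Psi_i)$ be the union of these bases. Then
the functions $\Psi_i:=|V|\,\theta^{-1}\overline\Psi_i$ form a Gauss
basis of $B$, and
\[
[\Psi_i,\Psi_i]^0_G=|V|\,[\overline\Psi_i,\overline\Psi_i]^0_{\overline G}.
\]
\end{corollary}

\begin{proof}
The function $\theta$ vanishes nowhere. By
Proposition~\ref{prop:descent}(ii), multiplication by $\theta$ is
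therefore an automorphism of the complex span of $\IBr(B)$. By part
(i) of that proposition, the $\Psi_i$ form an orthogonal basis of this
space, with the stated norms.

Let $\eta\in R\IBr(B)$, and let $\overline b$ be the block to which
$\overline\Psi_i$ belongs. Write $\eta'$ for the component of
$\theta\eta$ in $R\IBr(\overline b)$. Then
\[
[\eta,\Psi_i]^0_G=[\theta\eta,\overline\Psi_i]^0_{\overline G}
=[\eta',\overline\Psi_i]^0_{\overline G}\in R.
\]
This number lies outside $\fp$ if and only if $\eta'$ has height zero.
Since
$\varepsilon_{\overline b}(\eta')=\varepsilon_{\overline b}(\theta\eta)=\varepsilon_B(\eta)$,
Lemma~\ref{lem:height} shows that this happens if and only if $\eta$
has height zero.
\end{proof}


\section{\texorpdfstring{$p$}{p}-Solvable groups}\label{sec:solvable}

\begin{proof}[Proof of Theorem~\ref{thm:basis}]
We argue by induction on the index of $\bO_{p'}(\bZ(G))$ in $G$.

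Suppose first that $\bO_p(G)\ne1$, and let $V$ be a minimal normal
$p$-subgroup of $G$. The index is smaller for $G/V$, so the theorem
holds for all blocks of $G/V$. Since $|G|_p=|V|\,|G/V|_p$,
Corollary~\ref{cor:lift} gives the result for $B$.

Now let $\bO_p(G)=1$ and put $N:=\bO_{p'}(G)$. Then $\bC_G(N)\le N$ by
the Hall--Higman lemma. If $N$ is central, then $G=N$ is a $p'$-group.
In this case $B$ has a single character $\varphi$, and we take
$\Psi_\varphi=\varphi$.

So assume that $N$ is not central. Let $\nu\in\Irr(N)$ lie under $B$,
with inertia group $I$. By the reduction theorems of Fong and Reynolds
\cite[Chapter X, \S1]{Fei}, there is a block $B'$ of a central
extension $G'$ of $I/N$ by a $p'$-group with the following property.
There are bijections $\Irr(B)\to\Irr(B')$ and $\IBr(B)\to\IBr(B')$
that preserve decomposition numbers and divide all degrees by
$|G:I|\nu(1)$.

The Gram matrix of $[\ ,\ ]^0$ on $\IBr(B)$ is the inverse of the
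Cartan matrix. So we obtain an isometry $R\IBr(B)\to R\IBr(B')$. It
preserves the numbers $|G|_p/\varphi(1)_p$ and the property of having
height zero. Finally, $G'$ is $p$-solvable and
\[
|G':\bO_{p'}(\bZ(G'))|\le|I:N|<|G:\bO_{p'}(\bZ(G))|,
\]
so the theorem holds for $B'$ by induction, and hence for $B$.
\end{proof}

\begin{lemma}\label{lem:parseval}
Let $B$ be a block of a finite group with a Gauss basis $(\Psi_i)$,
and suppose that the norms $q_i:=[\Psi_i,\Psi_i]^0$ are rational. If
$\eta\in R\IBr(B)$ has height zero, then
\[
\sum_i\frac1{q_i}\le\Av\bigl([\eta,\eta]^0\bigr).
\]
\end{lemma}

\begin{proof}
We have $[\eta,\eta]^0=\sum_i|[\eta,\Psi_i]^0|^2/q_i$, and each
$[\eta,\Psi_i]^0$ is a non-zero element of $R$. Apply $\Av$ and use
\eqref{eq:amgm}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ineq}]
The function $\eta^0$ is an integral combination of $\IBr(B)$, so
$[\eta,\eta]^0$ is rational. The first inequality now follows from
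Theorem~\ref{thm:basis} and Lemma~\ref{lem:parseval}. It implies
\eqref{eq:main}, because $|G:D|_p$ divides $\varphi(1)$ for every
$\varphi\in\IBr(B)$. For the last assertion, take $\eta=1_G$.
\end{proof}

We turn to subsections, with $G$ again arbitrary. Recall that a
$B$-subsection is a pair $(u,b)$, where $u\in G$ is a $p$-element and
$b$ is a block of $C:=\bC_G(u)$ with $b^G=B$. For $\chi\in\Irr(B)$,
the function $\chi^u\colon x\mapsto\chi(ux)$ on $C^0$ is an $R$-linear
combination of $\IBr(C)$. Let $\chi^{u,b}$ be its component in
$R\IBr(b)$. Brauer's second main theorem yields
\begin{equation}\label{eq:sections}
k(B)=\sum_{(u,b)}l(b),\qquad
1=\sum_{(u,b)}[\chi^{u,b},\chi^{u,b}]^0_{\bC_G(u)},
\end{equation}
with $(u,b)$ running over representatives of the conjugacy classes of
$B$-subsections. The following fact is due to Brou\'e \cite{Bro}; we
include the short proof.

\begin{lemma}\label{lem:broue}
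If $\chi\in\Irr(B)$ has height zero, then $\chi^{u,b}$ has height zero
for every $B$-subsection $(u,b)$.
\end{lemma}

\begin{proof}
For $x\in C^0$ we have $\chi(ux)\equiv\chi(x)\pmod\fp$. So
$z_{\chi^u}$ is obtained from $z_{\chi^0}$ by deleting the terms
outside $C$. Since $b^G=B$, it follows that
\[
\varepsilon_b(\chi^{u,b})=\varepsilon_b(\chi^u)=\varepsilon_B(\chi^0).
\]
Now apply Lemma~\ref{lem:height}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:kB}]
Choose $\chi\in\Irr(B)$ of height zero, and let $(u,b)$ be a
$B$-subsection. By Theorem~\ref{thm:basis} and
Lemmas~\ref{lem:parseval} and~\ref{lem:broue},
\[
\sum_{\varphi\in\IBr(b)}\frac{\varphi(1)_p}{|\bC_G(u)|_p}
\le\Av\bigl([\chi^{u,b},\chi^{u,b}]^0\bigr).
\]
Sum over $(u,b)$ and use \eqref{eq:sections}. Every term on the left
is at least $1/|D|$, since the defect of $b$ is at most that of $B$.
\end{proof}

A single vector of a Gauss basis already bounds the number $k_0(B)$ of
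characters of height zero. Here only one centralizer needs to be
$p$-solvable.

\begin{proposition}
Let $B$ be a $p$-block of any finite group $G$, and let $(u,b)$ be a
$B$-subsection such that $\bC_G(u)$ is $p$-solvable. Then
$k_0(B)\le|\bC_G(u)|_p/\varphi(1)_p$ for every $\varphi\in\IBr(b)$.
\end{proposition}

\begin{proof}
Let $\Psi_\varphi$ be as in Theorem~\ref{thm:basis}, applied to $b$.
Let $\Psi$ be the class function of $G$ that vanishes outside the
$p$-section of $u$ and satisfies $\Psi(ux)=\Psi_\varphi(x)$ for
$x\in\bC_G(u)^0$. Its norm is $|\bC_G(u)|_p/\varphi(1)_p$. For
$\chi\in\Irr(B)$ we have $[\chi,\Psi]=[\chi^{u,b},\Psi_\varphi]^0\in R$.
By Lemma~\ref{lem:broue}, this is non-zero when $\chi$ has height
zero. Now apply $\Av$ to the identity
$[\Psi,\Psi]=\sum_{\chi\in\Irr(G)}|[\chi,\Psi]|^2$ and use
\eqref{eq:amgm}.
\end{proof}


\section{The blockwise Alperin weight conjecture}\label{sec:alperin}

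A $B$-weight is a pair $(Q,\varphi)$, where $Q\le G$ is a $p$-subgroup
and $\varphi$ is an irreducible character of $\bN_G(Q)/Q$ of defect
zero whose block in $\bN_G(Q)$ induces $B$. The blockwise Alperin
weight conjecture \cite{Alp} states that $l(B)$ is the number of
conjugacy classes of $B$-weights. For $p$-solvable groups it is a
theorem; see \cite{IN}.

Proposition~\ref{prop:descent} bounds the number of weights on any
given subgroup, in every finite group.

\begin{proposition}
Let $Q$ be a $p$-subgroup of a finite group $G$, let $b$ be a block of
$N:=\bN_G(Q)$, and let $\chi\in\Irr(b)$ have height zero. Then $b$
contains at most $|Q|\,[\chi,\chi]^0_N$ irreducible characters of
$N/Q$ that have defect zero in $N/Q$.
\end{proposition}

\begin{proof}
Apply Proposition~\ref{prop:descent} successively to the factors of a
chief series of $N$ below $Q$. Starting from $\chi^0$, we obtain an
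$R$-linear combination $\eta$ of $\IBr(N/Q)$ with
\[
[\eta,\eta]^0_{N/Q}=|Q|\,[\chi,\chi]^0_N
\]
and with $\varepsilon_{\overline b}(\eta)\ne0$ for every block
$\overline b$ of $N/Q$ contained in $b$. Each character in question
forms such a block, so it occurs in $\eta$ with a non-zero coefficient
from $R$. These characters have norm $1$ and are orthogonal to all
other irreducible Brauer characters. The claim follows from
\eqref{eq:amgm}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:principal}]
Let $\cF$ be the fusion system of $G$ on a Sylow $p$-subgroup $P$, and
put $\mu(G):=|G^0|/|G|$. We first show, by induction on $|P|$, that
$\mu(G)$ depends only on $\cF$. Sorting the elements of $G$ by their
$p$-parts gives
\[
1=\mu(G)+\sum_{u\ne1}\mu(\bC_G(u))
=\mu(G)+\sum_{u\ne1}\frac{\mu(\bC_G(u)/\langle u\rangle)}{|\langle u\rangle|},
\]
where $u$ runs over fully centralized representatives of the
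non-trivial $\cF$-classes in $P$. The fusion system of
$\bC_G(u)/\langle u\rangle$ is $\bC_\cF(u)/\langle u\rangle$, so
induction applies. Hence $|G^0|/|G|_{p'}=|P|\mu(G)$ depends only on
$\cF$.

The number of classes of $B_0$-weights also depends only on $\cF$.
Indeed, it is the sum, over the $\cF$-classes of centric subgroups
$Q$, of the number of characters of defect zero of $\Out_\cF(Q)$; see
\cite{KLLS}. We may therefore replace $G$ by a $p$-solvable group with
the same fusion system. Then the number of classes of $B_0$-weights is
$l(B_0)$, and Theorem~\ref{thm:ineq} applies.

Finally, if $P$ is abelian, then $\cF$ is the fusion system of the
$p$-solvable group $\bN_G(P)$, by Burnside's theorem.
\end{proof}


\section{Theorem \ref{thm:linear} and further applications}\label{sec:further}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
Let $\theta=\theta_V$. Since $V$ is faithful, $\theta(1)=1$ and
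$\theta(x)\in\fp$ for all $1\ne x\in H^0$. Hence $z_{\theta^0}=1$, and
so $\varepsilon_b(\theta^0)=1$ for every block $b$ of $H$. By
\eqref{eq:eps} and block orthogonality, $\theta$ has an irreducible
constituent in every block. Its coefficients lie in $R$ and its norm
is rational. Thus \eqref{eq:amgm} gives
\[
\bl(H)\le\sum_{\chi\in\Irr(H)}\Av\bigl(|[\theta,\chi]|^2\bigr)
=[\theta,\theta]=\frac1{|H|}\sum_{h\in H}|V:\bC_V(h_{p'})|.
\]
Apply this to each stabilizer $\bC_H(v)$ and add. As
$\bC_V(h)\le\bC_V(h_{p'})$, we obtain
\begin{align*}
\sum_v\bl(\bC_H(v))
&\le\frac1{|H|}\sum_{w\in V}\ \sum_{h\in\bC_H(w)}|V:\bC_V(h_{p'})|\\
&=\frac1{|H|}\sum_{h\in H}|\bC_V(h)|\,|V:\bC_V(h_{p'})|\le|V|.\qedhere
\end{align*}
\end{proof}

If $p\nmid|H|$, then $\bl(\bC_H(v))=k(\bC_H(v))$, and the sum of these
numbers is $k(V\rtimes H)$. So Theorem~\ref{thm:theta} and the lines
above are a complete proof of the $k(GV)$-theorem.

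As an illustration, let $p=2$ and let $H=C_7\rtimes C_3$ act on
$V=\FF_8$. The values of $\theta$ on the elements of orders $1$, $3$
and $7$ are $1$, $-2$ and $1\pm\sqrt{-7}$ respectively. One finds
\[
\theta=-1_H+\lambda+\overline\lambda+\xi-\overline\xi,
\]
where $\lambda\neq1_H$ is linear and $\xi(1)=3$. For $\eta=1_H$, both
sides of \eqref{eq:knorr} equal $5$. For $\eta=\xi+\overline\xi$, the
right side equals $4$. So the height zero hypothesis in
Theorem~\ref{thm:ineq} cannot be dropped.

We close with some evidence that Gauss bases exist in general. By
\eqref{eq:eps} and Lemma~\ref{lem:height}, an element
$\eta\in R\IBr(B)$ has height zero if and only if
$|D|\,[\eta,\varphi]^0\notin\fp$ for some $\varphi\in\IBr(B)$. Also,
$|D|$ is the largest elementary divisor of the Cartan matrix. Hence
the existence of a Gauss basis with given norms depends only on the
Cartan matrix up to a change of basic set.

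In particular, a block has a Gauss basis if it is perfectly isometric
to a block of a $p$-solvable group. This covers blocks with cyclic or
normal defect groups. Brou\'e's conjecture predicts that it covers all
blocks with abelian defect groups. By Corollary~\ref{cor:lift},
applied along a chief series, it follows that every block of $G$ has a
Gauss basis, and satisfies \eqref{eq:main}, whenever $G/\bO_p(G)$ has
cyclic Sylow $p$-subgroups.

For a simple group with non-abelian Sylow subgroups, consider the
principal $2$-block of $\PSL(2,7)$, with characters
$\chi_1,\chi_3,\overline\chi_3,\chi_6,\chi_7$ indexed by their
degrees. The three functions
\[
\chi_1+\chi_7\pm(\chi_3-\overline\chi_3),\qquad
-\chi_1+\chi_3+\overline\chi_3+2\chi_6+\chi_7
\]
form a Gauss basis with norms $4$, $4$ and $8$. These are the orders
of the $2$-subgroups in the three weights of the block, as proposed in
the introduction.


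\end{document}
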